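# Virasoro symmetries and bihamiltonian structures without semisimplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary Frobenius manifold, we prove that a tau-symmetric Hamiltonian deformation of the Principal Hierarchy has Virasoro symmetries $\partial Z/\partial s_m=(L_m+O_m)Z$, with $O_m$ differential polynomials, if and only if it is bihamiltonian. We then prove the Buryak–Rossi–Shadrin conjecture, which provides such a deformation for every homogeneous cohomological field theory (CohFT). It follows that every homogeneous CohFT satisfies the Virasoro constraints up to differential polynomials. For partial CohFTs we give a counterexample.

## 1. Results

### 1.1. Previous work

Dubrovin and Zhang [DZ1] constructed Virasoro symmetries of the Principal Hierarchy of any Frobenius manifold. For *semisimple* Frobenius manifolds, Liu, Wang and Zhang [LWZ1] extended them to every tau-symmetric bihamiltonian deformation, in the form $(L_m+O_m)Z$. In [LWZ2] they showed that the $O_m$ can be removed exactly when all central invariants equal $1/24$. They deduced that semisimple Dubrovin–Zhang (DZ) hierarchies are bihamiltonian. These proofs depend on canonical coordinates.

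Buryak, Rossi and Shadrin [BRS] conjectured an explicit second bracket for the double ramification (DR) hierarchy of any homogeneous CohFT. This was proved up to genus one [BB], for semisimple CohFTs [BR2], and for their lifts by Frobenius algebras [CMS]. The general question, including its version for partial CohFTs, is posed as open in [CMS].

The exact Virasoro constraints are known for semisimple theories [Gi, Te] and for particular targets, such as curves [OP] and, in a recent preprint, complete intersections [OA].

### 1.2. Setting

Let $V$ have a basis $e_1=e,e_2,\dots$, a metric $\eta$ and dual basis $e^\alpha$. Consider a Frobenius manifold with flat coordinate $u\in V$, product $\cdot$, flat unit $e$ and Euler field $E=(1-\frac\delta2-\mu)u+r$. Here $\mu$ is skew, $\mu e_\alpha=\mu_\alpha e_\alpha$ and $\mu_1=-\delta/2$. Functions of $u$ may be smooth or holomorphic on a convex domain, or formal power series.

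Fix a calibration $S=1+\sum_{p\ge1}S_p(u)z^{-p}$. This means that $S_1e=u$, $S^*(-z)S(z)=1$, $\partial_vS=z^{-1}v\cdot S$ for $v\in V$, and $S\ell_0S^{-1}=\tilde\ell_0$, where
$$\ell_0=z\partial_z+\tfrac12+\mu+R,\qquad \tilde\ell_0=z\partial_z+\tfrac12+\mu+z^{-1}E\cdot{}.$$
The matrix $R\in z^{-1}\mathrm{End}(V)[z^{-1}]$ is independent of $u$, and $R^*(-z)=-R(z)$.

For $I=(\alpha,p)$ put $\sigma_I=S_pe_\alpha$, and write $\mathbf 1=(1,0)$. Let $\partial=\partial_x$. The Principal Hierarchy is $\partial_Iu=\sigma_I\cdot u_x$. Its two-point functions and second Poisson operator are
$$\Omega^0_{\alpha,p;\beta,q}=\sum_{j=0}^p(-1)^j\eta(S_{p-j}e_\alpha,S_{q+1+j}e_\beta),\qquad P^0\xi=E\cdot\xi_x+u_x\cdot(\tfrac12+\mu)\xi .$$
One has $\partial_v\Omega^0_{IJ}=\eta(v\cdot\sigma_I,\sigma_J)$.

Let $\mathcal A$ be the ring of power series in $\epsilon$ whose coefficients are differential polynomials in $u$. The *differential degree* counts $x$-derivatives. The *degree* is the differential degree minus the power of $\epsilon$, and $\mathcal A_k$ is the part of degree $k$. We write $\nabla$ for the variational gradient with respect to $\eta$.

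**Definition.** A *tau-symmetric deformation* is a family $\Omega_{IJ}=\Omega_{JI}\in\Omega^0_{IJ}+\epsilon^2\mathcal A_2$ for which the flows
$$\partial_Iu=X_I:=\partial\nabla H_I,\qquad H_{\alpha,p}=\int\Omega_{\alpha,p+1;\mathbf 1}\,dx,$$
satisfy $\partial_{\mathbf 1}=\partial$ and make $\partial_K\Omega_{IJ}$ symmetric in $I,J,K$. (The flows then commute.) It is *bihamiltonian* if the flows preserve a Poisson operator $P=P^0+O(\epsilon^2)$ of degree 1 that is compatible with $\partial$.

The deformations of [LWZ1], in the normal form of its §2.4, are bihamiltonian in this sense.

Introduce variables $t^I,f_I$ of degree $-1$, with $\partial_It^J=\delta_I^J$ and $\partial_If_J=\Omega_{IJ}$. They represent the times and the derivatives $f_I=\partial_I\mathcal F$ of $\mathcal F=\epsilon^2\log Z$. The *tau-cover* $\mathcal B$ consists of possibly infinite sums of monomials in $t$ of bounded degree, with coefficients in $\mathcal A[f_I]$. Derivations act termwise and obey the chain rule.

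An element $G\in\mathcal B$ *generates a symmetry of the tau-cover* if some derivation $\mathcal D$ of $\mathcal B$ kills $t$ and $\epsilon$, commutes with all $\partial_I$, and satisfies $\mathcal Df_I=\partial_IG$. We then put $\mathcal D\mathcal F=G$.

Following Givental [Gi], set $\omega(a,b)=[z^{-1}]\,\eta(a(-z),b(z))$ and
$$\ell_m=z^{-1}(z\ell_0)^{m+1},\quad \mathbf f=\sum t^{\alpha,p}e_\alpha z^p+\sum f_{\alpha,p}e^\alpha(-z)^{-p-1},\quad Q_m=\tfrac12\omega(\mathbf f,\ell_m\mathbf f).$$
The operator $L_m$ of [DZ1] is the normal ordering of $\epsilon^{-2}Q_m$ with $f_I=\epsilon^2\partial/\partial t^I$, plus $\frac14\delta_{m,0}\operatorname{tr}(\frac14-\mu^2)$. Hence a flow
$$\partial Z/\partial s_m=(L_m+O_m)Z,\qquad O_m\in\mathcal A_0,\tag{1}$$
is the same as a generator $G_m=Q_m+\epsilon^2N_m$ with $N_m\in\mathcal A_0$.

### 1.3. New results

**Theorem A.** For a tau-symmetric deformation of the Principal Hierarchy of any Frobenius manifold, the following are equivalent.

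- (a) It is bihamiltonian.
- (b) Its tau-cover has a symmetry (1) for every $m\ge-1$.
- (c) Its tau-cover has a symmetry (1) for $m=1$.

Each $O_m$ is then unique up to a constant. Exactly one choice of constants gives $[\partial_{s_k},\partial_{s_l}]=(l-k)\partial_{s_{k+l}}$.

The main theorem of [LWZ1] is the semisimple case of (a)⇒(b) and of the last two assertions.

Our CohFTs have an even state space $V$ and a flat unit $e$, as in [BRS]. A CohFT is *homogeneous* if, whenever $\mu v_i=\nu_iv_i$,
$$\operatorname{Deg}c_{g,n}(v_1,\dots,v_n)+\pi_*c_{g,n+1}(v_1,\dots,v_n,r)=\Big(\sum\nu_i+\tfrac\delta2(2g-2+n)\Big)c_{g,n}(v_1,\dots,v_n).\tag{2}$$
Here Deg multiplies $H^{2k}$ by $k$. Let $\mathcal U$ be multiplication by $r$ at $u=0$.

The DR hierarchy is a tau-symmetric deformation, for the calibration with $S|_{u=0}=1$ and $R=\mathcal U/z$ [Bu, BDGR]. Its Hamiltonians are $H_I=\bar g_I$. Let $\mathsf H$ be the Hessian operator of its potential $\bar g$ (see §5). For a differential operator $\mathsf K$ write $\dot{\mathsf K}=[\mathsf K,x]$.

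**Theorem B (the conjecture of [BRS]).** For every homogeneous CohFT, the operator
$$P=\partial\,\mathsf H(\tfrac12+\mu)+(\tfrac12-\mu)\mathsf H\,\partial+\mathcal U\partial+\partial\,\dot{\mathsf H}\,\partial\tag{3}$$
is Poisson, compatible with $\partial$, and preserved by the DR flows. With $\bar g_{\alpha,-1}=\int\eta(e_\alpha,u)dx$,
$$P\nabla\bar g_{\alpha,p}=(p+\tfrac32+\mu_\alpha)\,\partial\nabla\bar g_{\alpha,p+1}+\mathcal U^\beta_\alpha\,\partial\nabla\bar g_{\beta,p},\qquad p\ge-1.\tag{4}$$

The operator $K_2$ of [BRS] is $P\eta^{-1}$.

**Theorem C.** The DR and DZ hierarchies of every homogeneous CohFT have Virasoro symmetries (1). Let $Z=\exp(\epsilon^{-2}F)$ be its partition function, and let $\tilde L_m$ be $L_m$ with $t^{1,1}$ replaced by $t^{1,1}-1$. Then
$$(\tilde L_m+O_m)Z=0,\qquad m\ge-1,$$
where the $O_m$ are those of the DZ hierarchy. In particular, the genus $g$ part of $Z^{-1}\tilde L_mZ$ is a differential polynomial of differential degree $2g-2$ in the functions $\partial^2F/\partial t^{1,0}\partial t^{\alpha,0}$.

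The Virasoro conjecture is the further assertion $O_m=0$, which we do not prove.

**Proposition D.** There is a homogeneous partial CohFT of rank 4 whose DR flows preserve no deformation of $P^0$. For this theory (4) fails, and there is no symmetry (1) with $m=1$.

## 2. Rigidity

Let $\mathsf H_I$ be the linearization of $\nabla H_I$. It is self-adjoint and equals $\sigma_I\cdot$ at $\epsilon=0$. Call a $V$-valued element $Y$ a *symmetry*, and $\xi$ a *cosymmetry*, if for all $I$
$$\partial_IY=\partial\,\mathsf H_IY,\qquad \partial_I\xi=\mathsf H_I\,\partial\xi .$$
The flows preserve an operator $P$ precisely when
$$\partial_I(P)=\partial\,\mathsf H_IP-P\,\mathsf H_I\partial .\tag{5}$$
Such an operator sends cosymmetries to symmetries.

The next lemma replaces the cohomology computations used in [LWZ1].

**Lemma 1.** Adjoin to $\mathcal A$ the jets of finitely many variables $\xi$ (possibly none) that evolve as cosymmetries. If every term of a differential polynomial symmetry $Y$ has differential degree at least 2, then $Y=0$.

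*Proof.* Suppose $Y\neq0$, and replace it by its lowest nonzero coefficient in $\epsilon$. This satisfies the dispersionless equations. Pass to Taylor series at a point $u^\circ$ where the series of $Y$ is nonzero. Since $\sigma_{1,1}=u$ and $\sigma_{\alpha,0}=e_\alpha$, a combination $\partial_t$ of the flows satisfies
$$u_t=(u-u^\circ)\cdot u_x,\qquad \xi_t=(u-u^\circ)\cdot\xi_x,\qquad Y_t=\partial((u-u^\circ)\cdot Y).$$

Write $u-u^\circ=\phi e+v$, with $v$ in the span of $e_2,e_3,\dots$, and denote $x$-derivatives by numerical subscripts. The product does not depend on $\phi$, and
$$u_t=\phi\phi_1e+\partial(\phi v)+v\cdot v_1,\qquad(\partial_t-\phi\partial)Y=\phi_1Y+\partial(v\cdot Y).$$
Modulo operators that do not raise the degree in $\phi_1$, the Leibniz rule gives $\partial\equiv\phi_1\partial_\phi$ and $\partial_t-\phi\partial\equiv\phi_1W$. Here $W$ is the diagonal derivation with weights
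$$\phi:0,\qquad\phi_1:1,\qquad\phi_s:s+1\ (s\ge2),\qquad v_s:s+1,\qquad\xi_s:s.$$

The leading term $Y'$ of $Y$ in $\phi_1$ therefore satisfies $(W-1)Y'=v\cdot\partial_\phi Y'$. Its part of lowest order in $v$ is killed by $W-1$. But the weight of each monomial is at least its differential degree, hence at least 2. This is a contradiction. ∎

**Corollary 2.**

1. If $\rho\in\mathcal A_k$, $k\ge1$, and $\partial_I\rho\in\partial\mathcal A$ for all $I$, then $\rho\in\partial\mathcal A_{k-1}$.
2. If $C_{KL}=C_{LK}\in\mathcal A_2$ and $\partial_IC_{KL}$ is totally symmetric, then $C_{KL}=\partial_K\partial_LN$ for some $N\in\mathcal A_0$.
3. A skew-adjoint operator $P$ of degree 1 with coefficients in $\mathcal A$ that satisfies (5) is Poisson and compatible with $\partial$.

*Proof.* (1) The symmetry $\partial\nabla\int\rho$ vanishes by Lemma 1. As $\partial$ is injective in positive degree, $\nabla\int\rho=0$, so $\rho$ is a total derivative.

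(2) By (1), $C_{K\mathbf 1}=\partial B_K$ with $B_K\in\mathcal A_1$. Then $\partial C_{KL}=\partial\partial_LB_K$, so $C_{KL}=\partial_LB_K$. In particular $\partial_LB_{\mathbf 1}=\partial B_L$. By (1) again, $B_{\mathbf 1}=\partial N$, and so $B_L=\partial_LN$.

(3) The Schouten brackets $[P,P]$ and $[P,\partial]$ are invariant trivectors of degree 2. Write either one as $\int\eta(Y(\xi,\xi'),\xi'')dx$. Invariance says that $Y(\xi,\xi')$ is a symmetry when $\xi,\xi'$ evolve as cosymmetries. Lemma 1 gives $Y=0$. ∎

## 3. Proof of Theorem A

We generate the symmetries from the Galilean one by the recursion operator. This idea goes back to [ZM] for KdV and to [DZ2] in the dispersionless case.

### 3.1. Dispersionless identities

Put $J_m^I=\partial Q_m/\partial f_I$, the coefficient of $e_I:=e_\alpha z^p$ in $\ell_m\mathbf f$. It is a linear form in $t,f$. Each variable occurs in finitely many $J_m^I$, and only finitely many $J^I_m$ involve $f$. For any deformation,
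$$\partial_K\partial_LQ_m=\sum_IJ_m^I\,\partial_I\Omega_{KL}+\omega(\partial_L\mathbf f,\ell_m\partial_K\mathbf f),\tag{6}$$
and the last term lies in $\mathcal A_0$.

**Lemma 3.** At $\epsilon=0$ put $\xi^0_m=(\partial_{\alpha,0}Q_m)e^\alpha$ and $Y_m^0=\partial\xi^0_m$. Then, at $\epsilon=0$,
$$Y^0_m=\sum_IJ^I_mX_I+E^{m+1},\qquad P^0\xi_m^0=Y^0_{m+1},\qquad d\Omega^0_{KL}(Y^0_m)=\partial_K\partial_LQ_m .$$

*Proof.* The formula for $\Omega^0$ says that $\partial_I\mathbf f=S^{-1}[Se_I]_+$, where $+$ denotes nonnegative powers of $z$. Put $\mathbf g_m=S\ell_m\mathbf f$ and $\tilde\ell_m=S\ell_mS^{-1}$. Since $S$ preserves $\omega$,
$$[z^{-1}]\mathbf g_m=\xi^0_m,\qquad [z^0]\mathbf g_m=\sum J_m^I\sigma_I .$$
For $a\in V[z]$ we have $\tilde\ell_ma\in z^{-1}E^{m+1}\cdot a(0)+V[z]$.

The first identity is now the $z^{-1}$ coefficient of $\partial\mathbf g_m=z^{-1}u_x\cdot\mathbf g_m+\tilde\ell_me$. The second follows from the first, because $\mathbf g_{m+1}=\tilde\ell_0z\mathbf g_m$ gives
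$$[z^0]\mathbf g_{m+1}=(\tfrac12+\mu)\xi^0_m+E\cdot[z^0]\mathbf g_m .$$
For the third, the last term of (6) equals $\omega([Se_L]_+,\tilde\ell_m[Se_K]_+)=\eta(\sigma_L,E^{m+1}\cdot\sigma_K)$. ∎

The calibration equation also gives
$$P^0S=u_x\cdot\big(S(\tfrac12+\mu+R)-z\,\partial S/\partial z\big).$$
So each $P^0\sigma_I$ is a finite constant combination of the $X_J|_{\epsilon=0}$. These fields are linearly independent, because $\partial_eS=S/z$ and $S_0=1$.

### 3.2. Potentials and uniqueness

Put $w_\alpha=\Omega_{\alpha,0;\mathbf 1}$. By Corollary 2(1), $w_\alpha=\eta(e_\alpha,u)+\partial\gamma_\alpha$ with $\gamma_\alpha\in\epsilon^2\mathcal A_1$. The vector $\varphi=(f_{\alpha,0}-\gamma_\alpha)e^\alpha$ satisfies
$$\partial\varphi=u,\qquad\partial_I\varphi=\nabla H_I.\tag{7}$$
Indeed, the two sides of the second equation have degree 0, have the same $x$-derivative, and agree at $\epsilon=0$.

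A generator $G$ determines $\mathcal D$, since $\mathcal Dw_\alpha=\partial\partial_{\alpha,0}G$ and $u$ is a differential polynomial in $w$. Suppose $G=\epsilon^2N$ with $N\in\mathcal A_0$. Then $\mathcal Du$ is a symmetry with entries in $\epsilon^2\mathcal A_2$, so it vanishes by Lemma 1. Hence $\partial^2N=0$ and $N$ is constant. This proves that $O_m$ is unique up to a constant.

### 3.3. (a) implies (b)

We construct inductively symmetries $Y_m\in V\otimes\mathcal B$ of degree 0 such that
$$Y_m\equiv\sum_IJ_m^IX_I\pmod{V\otimes\mathcal A},\qquad Y_m\equiv Y_m^0\pmod{\epsilon^2}.\tag{8}$$

*The case $m=-1$.* The vector field $y=e-\partial\nabla\int\gamma_1$ preserves the Poisson operator $\partial$. By (7), $\Omega_{I\mathbf 1}=\eta(e,\nabla H_I)+\partial_I\gamma_1$. Integration by parts gives $y(H_I)=\int\Omega_{I\mathbf 1}$. Therefore $[y,X_{\alpha,p}]=X_{\alpha,p-1}$ as derivations, where $X_{\alpha,-1}=0$. This says that $Y_{-1}=y+\sum t^{\alpha,p+1}X_{\alpha,p}$ is a symmetry. It satisfies (8).

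*Lifting to the tau-cover.* Given $Y_m$, define $\mathcal D_m:\mathcal A\to\mathcal B$ by $\mathcal D_m\partial^su=\partial^sY_m$. It commutes with the flows. The elements $\partial J^I_m$ lie in $\mathcal A$ and almost all vanish, so
$$\mathcal D_ma\equiv\sum_IJ^I_m\,\partial_Ia\pmod{\mathcal A}\qquad(a\in\mathcal A).\tag{9}$$
By (6), (9) and Lemma 3, the differences $\mathcal D_m\Omega_{KL}-\partial_K\partial_LQ_m$ lie in $\epsilon^2\mathcal A_2$. Their derivatives along the flows are totally symmetric. By Corollary 2(2), they equal $\epsilon^2\partial_K\partial_LN_m$ for some $N_m\in\mathcal A_0$.

Put $G_m=Q_m+\epsilon^2N_m$ and $\mathcal D_mf_I=\partial_IG_m$. Then $[\mathcal D_m,\partial_K]f_L=0$, so $G_m$ generates a symmetry of the tau-cover.

*The induction step.* By (7), $\xi_m=\mathcal D_m\varphi$ is a cosymmetry. Thus
$$Y_{m+1}:=P\,\mathcal D_m\varphi\tag{10}$$
is a symmetry. By Lemma 3 it equals $Y^0_{m+1}$ modulo $\epsilon^2$. Modulo $V\otimes\mathcal A$ we have
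$$\xi_m\equiv\sum J^I_m\nabla H_I+\frac{\partial Q_m}{\partial t^{\alpha,0}}e^\alpha,\qquad Y_{m+1}\equiv\sum J^I_m\,P\nabla H_I+\frac{\partial Q_m}{\partial t^{\alpha,0}}Pe^\alpha,$$
where the partial derivative is taken at fixed $f$.

Both $\nabla H_I$ and $e^\alpha$ are cosymmetries. So $P\nabla H_I$ and $Pe^\alpha$ are symmetries of degree 1. At $\epsilon=0$ they are finite constant combinations of the $X_J$, by §3.1. By Lemma 1 they equal the same combinations to all orders.

Hence $Y_{m+1}\equiv\sum\hat J^IX_I$, where the $\hat J^I$ are linear forms in $t,f$ with constant coefficients. Setting $\epsilon=0$ and using linear independence gives $\hat J^I=J^I_{m+1}$. This proves (8) for $m+1$.

### 3.4. Commutators

The commutator $[\mathcal D_k,\mathcal D_l]$ is generated by $\mathcal D_kG_l-\mathcal D_lG_k$. Modulo $\epsilon^2\mathcal A_0$,
$$\mathcal D_kG_l\equiv\sum J_l^I\frac{\partial Q_k}{\partial t^I}+\sum J^I_lJ^K_k\Omega_{IK}+\epsilon^2\sum\big(J_l^I\partial_IN_k+J_k^I\partial_IN_l\big).$$
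The last two sums are symmetric in $k,l$. Antisymmetrizing the first gives $\frac12\omega(\mathbf f,[\ell_k,\ell_l]\mathbf f)=(l-k)Q_{k+l}$. By §3.2,
$$\mathcal D_kG_l-\mathcal D_lG_k=(l-k)G_{k+l}+\epsilon^2c_{k,l}$$
with constants $c_{k,l}$. As in [LWZ1], this central extension splits uniquely. Explicitly, the conditions $c_{0,m}=0$ for $m\ne0$ and $c_{-1,1}=0$ fix all the additive constants. The Jacobi identity with $\mathcal D_0$ then gives $(k+l)c_{k,l}=0$, so every $c_{k,l}$ vanishes.

### 3.5. (c) implies (a)

Let $Y=\mathcal D_1u$. By (6), the congruence (9) holds for $a=w_\alpha$, and hence on all of $\mathcal A$. Since also $w_\alpha\equiv\eta(e_\alpha,u)$ modulo $\epsilon^2$, the symmetry $Y$ satisfies (8).

The only forms $J_1^I$ that involve $f$ are given by
$$J_1^{\beta,0}e_\beta=(\tfrac14-\mu^2)f_{\alpha,0}e^\alpha+(\text{terms in }t).$$
Thus $Y$ is a function of $t$ and the jets of $\varphi$. Let $\mathsf L$ be its linearization with respect to $\varphi$, and put $P=\frac12(\mathsf L-\mathsf L^\dagger)$.

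Modulo operators with coefficients in $\mathcal A$, both $\mathsf L$ and $\mathsf L^\dagger$ equal $\sum J_1^I\,\partial\mathsf H_I\partial$. So $P$ has coefficients in $\mathcal A$, and it has degree 1. Linearizing the symmetry equation gives
$$\partial_I(\mathsf L)=\partial\mathsf H_I\mathsf L-\mathsf L\mathsf H_I\partial+\partial\circ\mathcal D_1(\mathsf H_I)\circ\partial .$$
The last term is self-adjoint, so $P$ satisfies (5). By Corollary 2(3), it is Poisson and compatible with $\partial$.

It remains to compute $P$ modulo $\epsilon^2$. Let $\mathsf E,\mathsf C,\kappa$ be multiplication by $E$, $u_x$ and $(1-\frac\delta2+\mu)E$ respectively. The calibration equation gives $\mathsf E=S_1+[S_1,\mu]+[z^{-1}]R$. It follows that
$$\mathsf E_x=\mathsf C+[\mathsf C,\mu],\qquad d(E^2)=\kappa+\mathsf E-\mu\mathsf E-\mathsf E\mu .$$
Also $\sum(\partial J^I_1)\sigma_I=[z^0]\tilde\ell_1e=(1-\frac\delta2+\mu)E$. By Lemma 3,
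$$\mathsf L\equiv\sum J_1^I\,\partial\circ(\sigma_I\cdot)\circ\partial+\mathsf C(\tfrac14-\mu^2)+d(E^2)\,\partial .$$
The first sum contributes $-\kappa\partial-\partial\circ\kappa$ to $\mathsf L-\mathsf L^\dagger$, which cancels the other terms containing $\kappa$. What remains is
$$2\mathsf E\partial+\mathsf E_x+\mu\mathsf E_x+\mathsf E_x\mu-[\mathsf C,\mu^2]=2\mathsf E\partial+\mathsf C(1+2\mu)=2P^0 .$$
As (b)⇒(c) is trivial, Theorem A is proved. ∎

## 4. An identity for $\lambda_g$-integrals

### 4.1. Double ramification cycles

Let $A=(a_1,\dots,a_n)$ be integers with sum zero, put $a_K=\sum_{i\in K}a_i$, and let $\chi=2g-2+n>0$. We use the following known facts about $\mathrm{DR}_g(A)\in H^{2g}(\overline{\mathcal M}_{g,n})$ [BSSZ, JPPZ, CJ, Sp].

- It is an even polynomial in $A$, and $\mathrm{DR}_g(0)=(-1)^g\lambda_g$.
- Adding a marking of weight zero corresponds to pullback.
- Its restriction to a separating boundary divisor is the product of the two DR cycles, with the balancing weights at the node.

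A *cut* $\Gamma$ consists of a partition $I'\sqcup I''$ of the markings, positive integers $k_1,\dots,k_p$ ($p\geq1$) with sum $a_{I'}$, and genera with $g'+g''+p-1=g$. We require that $\chi'=2g'-2+|I'|+p$ and $\chi-\chi'$ be positive. Let $\iota_\Gamma:M'\times M''\to\overline{\mathcal M}_{g,n}$ glue the two curves at $p$ nodes. For classes $\phi_\Gamma$ on $M'\times M''$ put
$$\Sigma[\phi]=\sum_\Gamma\frac{k_1\cdots k_p}{p!}\,\iota_{\Gamma*}\Big(\phi_\Gamma\cdot\mathrm{DR}_{g'}(A_{I'},-k)\otimes\mathrm{DR}_{g''}(A_{I''},k)\Big).$$

The splitting formula [BSSZ, Theorems 4 and 5] states that, for each marking $s$,
$$a_s\psi_s\,\mathrm{DR}_g(A)=\Sigma\big[1_{s\in I'}-\chi'/\chi\big].\tag{11}$$
For $a_s\neq0$ this is Theorem 4 there. For $a_s=0$ it is the difference of the two theorems.

For $\Delta=\mathrm{DR}_g(d,-d,0,\dots,0)$ with $d\ge1$, every cut has $1\in I'$ and $2\in I''$. Then (11) gives
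$$\Sigma[\chi']=d\chi\psi_2\Delta,\qquad\Sigma[1]=d(\psi_1+\psi_2)\Delta,\qquad\Sigma[1_{j\in I'}]=d\psi_2\Delta\quad(j\ge3).\tag{12}$$

### 4.2. A derivation

For $\emptyset\ne K\not\ni2$, let $D_{h,K}=\iota_*1$ be the separating divisor whose first component has genus $h$ and markings $K$. Let $\psi',\psi''$ be the cotangent classes at the node on the first and second component. The symbol $\sum_{1|2}$ denotes summation over those divisors with $1\in K$.

Let $\mathcal T$ be the polynomial ring on formal symbols $\psi_i$ and $D_{h,K}$, each of degree 1. Define a derivation $\mathsf X:\mathcal T\to H^*(\overline{\mathcal M}_{g,n})$ by
$$\mathsf X\psi_1=\psi_1^2,\qquad\mathsf X\psi_2=-\psi_2^2,\qquad\mathsf XD_{h,K}=\iota_*(\psi''-\psi')\quad\text{if }1\in K,$$
and by zero on the other generators. Let $\operatorname{Deg}'$ be Deg on the first Künneth factor of $H^*(M'\times M'')$.

**Lemma 4.** For the cuts of $\Delta$ and for $T\in\mathcal T$ of degree $\tau$,
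$$\Sigma[\operatorname{Deg}'\iota_\Gamma^*T]=d\,(\tau\psi_2T+\mathsf XT)\,\Delta .$$

*Proof.* By the projection formula, both sides are derivations in $T$. So it suffices to check generators. For $T=\psi_i$ the claim follows from (12).

Let $T=D_{h,K}$. A node of the first curve that separates the glued curve has all $p$ gluing points on the side of marking 2. Hence $\operatorname{Deg}'\iota_\Gamma^*T$ is the divisor of $M'$ splitting off genus $h$ and markings $K$, if that divisor exists, and is otherwise zero. There is one exception: if $\Gamma$ is the divisor $D_{h,K}$ itself, the class is $-\psi'$.

By factorization of DR cycles, the nonexceptional terms form a sum over cuts of the second component of $D_{h,K}$, with the node on the first side of the cut.

If $1\notin K$, the node has weight zero, and (12) gives $d\psi_2D_{h,K}\Delta$. If $1\in K$, the node has weight $d$, and (12) gives $d\,\iota_*(\psi''+\psi_2)\Delta$. In that case the exceptional term adds $-d\,\iota_*(\psi')\Delta$. ∎

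### 4.3. The identity

Fix a homogeneous CohFT and vectors with $\mu v_i=\nu_iv_i$. Put $c=c_{g,n}(v_1,\dots,v_n)$, and let $c^{(i)}$ be this class with $v_i$ replaced by $\mathcal Uv_i$. For a cut, or for a separating divisor ($p=1$), put
$$\mathsf m=\sum_{j=1}^pc_{g'}(v_{I'},e_{\alpha_1},\dots,\mu e_{\alpha_j},\dots,e_{\alpha_p})\otimes c_{g''}(v_{I''},e^{\alpha_1},\dots,e^{\alpha_p}).$$

**Proposition 5.** For $T\in\mathcal T$ set
$$\Phi=(\mathsf XT)\,c+T\Big(\big((1+\nu_1)\psi_1-(1+\nu_2)\psi_2\big)c+c^{(1)}-c^{(2)}\Big).$$
Then
$$\int_{\overline{\mathcal M}_{g,n}}\lambda_g\Big(\Phi+T\sum_{1|2}\iota_*\mathsf m\Big)=0.\tag{13}$$

*Proof.* We may assume that $T$ is homogeneous of degree $\tau$. We prove an identity on $\Delta$ and then take its linear term in $d$.

*Step 1.* We claim that for every $d\geq1$,
$$d\int\Delta\,\Phi+\int T\,\Sigma[\mathsf m]=0.\tag{14}$$
Write $\iota_\Gamma^*c=c'\otimes c''$, with contractions understood, and apply (2) to $c'$. Only classes of degree $\chi'-1$ pair nontrivially with the DR cycle on $M'$. Therefore
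$$\int T\,\Sigma[\mathsf m]=\int Tc\;\Sigma\Big[(1-\tfrac\delta2)\chi'-1-\sum_{i\in I'}\nu_i\Big]-\int c\;\Sigma[\operatorname{Deg}'\iota_\Gamma^*T]+\int T\,\Sigma[\pi_*c'(\dots,r)\otimes c''].$$
By (12) and Lemma 4, the first two terms add up to
$$d\int\Delta\,c\,\Big(\Big[(1-\tfrac\delta2)\chi-1-\tau-\sum_{i\ne2}\nu_i\Big]\psi_2T-(1+\nu_1)\psi_1T-\mathsf XT\Big).$$

Let $B_i\subset\overline{\mathcal M}_{g,n+1}$ be the divisor where markings $i$ and $n+1$ collide. The third term is a sum over the cuts of $\pi^*\Delta$ with $n+1\in I'$, omitting only the cut $B_1$. Using (12) and $\psi_2=\pi^*\psi_2+B_2$, it equals
$$d\int\Delta\,T\big(\psi_2\,\pi_*c_{g,n+1}(v_1,\dots,v_n,r)+c^{(2)}-c^{(1)}\big).$$
By (2) and dimension, the pushforward in this integral can be replaced by $\big(\sum\nu_i-(1-\frac\delta2)\chi+2+\tau\big)c$. The total coefficient of $\psi_2Tc$ is then $1+\nu_2$, which proves (14).

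*Step 2.* We claim that the cuts with $p\ge2$ contribute to (14) a polynomial in $d$ divisible by $d^2$. There are no such cuts if $g=0$, so assume $g\geq1$.

Let $\jmath:\overline{\mathcal M}_{g-1,n+2}\to\overline{\mathcal M}_{g,n}$ glue two extra markings $\circ,\bullet$. Put
$$\tilde c=c_{g-1,n+2}(v_1,\dots,v_n,\mu e_\alpha,e^\alpha).$$
For integers $a$ and $l\ge0$, consider the cuts of $\mathrm{DR}_{g-1}(a,-a,0,\dots,0,l-a,a-l)$. Let $W(a,l)$ be the part of $\Sigma[1]$ with $1,\circ\in I'$ and $2,\bullet\in I''$, and set
$$\mathsf w(a,l)=\int\jmath^*T\;\tilde c\;W(a,l).$$
The node weights in $W(a,l)$ sum to $l$. Because of the factor $\prod k_i$, we may allow zero weights in the sum. Polynomiality of DR cycles then shows that $\mathsf w$ is a polynomial, with $\mathsf w(a,0)=0$.

In a cut of $\Delta$ with $p\ge2$, single out the node carrying $\mu$ and call its weight $d-l$. This changes $1/p!$ to $1/(p-1)!$. By the gluing axioms, including the one for nonseparating nodes, these cuts contribute
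$$\sum_{l=0}^{d-1}(d-l)\,\mathsf w(d,l).\tag{15}$$

At $a=0$, markings 1 and 2 both have weight zero, so (11) gives $\Sigma[1_{1\in I'}]=\Sigma[1_{2\in I'}]$. Hence
$$W(0,l)=\Sigma[1_{1\in I',\,2\in I''}]=\Sigma[1_{2\in I',\,1\in I''}].$$
Since DR cycles are even, interchanging $\circ$ and $\bullet$ interchanges these two sums. So $W(0,l)$ is invariant under this interchange, and so is $\jmath^*T$. But $\tilde c$ changes sign, because $\mu$ is skew.

Thus $\mathsf w(0,l)=0$, and $\mathsf w(d,l)$ is divisible by $d$. Summing a polynomial over $0\le l\le d-1$ produces another factor of $d$. So (15) is divisible by $d^2$.

*Step 3.* Take the coefficient of $d$ in (14). Each cut with $p=1$ carries a factor $d$, and $\mathrm{DR}_{g'}(0)\otimes\mathrm{DR}_{g''}(0)=(-1)^g\iota^*\lambda_g$. The coefficient is therefore $(-1)^g$ times the left side of (13). ∎

For the trivial CohFT, (13) gives $(a+1)\langle\tau_{a+1}\tau_b\cdots\lambda_g\rangle=(b+1)\langle\tau_a\tau_{b+1}\cdots\lambda_g\rangle$. This agrees with the $\lambda_g$ formula of Faber and Pandharipande [FP].

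## 5. Proof of Theorem B

### 5.1. The theta divisor

Now let $A$ be arbitrary. The class $\lambda_g$ vanishes on the locus of curves with a nonseparating node. Hain's formula [Ha, MW] gives
$$\Lambda:=\lambda_g\mathrm{DR}_g(A)=\lambda_g\frac{\Theta^g}{g!},\qquad\Theta=\tfrac12\sum a_i^2\psi_i-\tfrac12\sum a_K^2D_{h,K}.$$
On a separating divisor, $\iota^*\Theta=\Theta'+\Theta''$, where primes refer to the two components.

For classes, a dot will denote the derivative in $A$ along $(1,-1,0,\dots,0)$. Thus
$$\dot\Theta=a_1\psi_1-a_2\psi_2-\sum_{1|2}a_KD_{h,K}.$$
On the two components, the dot refers to the ordered pairs (1, node) and (node, 2).

Subtracting two instances of (11) and multiplying by $\lambda_g$ gives
$$(a_1\psi_1-a_2\psi_2)\Lambda=\sum_{1|2}a_K\,\iota_*(\Lambda'\otimes\Lambda'').\tag{16}$$
Equivalently, $\lambda_g\Theta^g\dot\Theta=0$. This holds for every pair of markings, so Euler's identity gives $\lambda_g\Theta^{g+1}=0$.

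Next,
$$\begin{aligned}2\mathsf X\Theta&=a_1^2\psi_1^2-a_2^2\psi_2^2+\sum_{1|2}a_K^2\,\iota_*(\psi'-\psi'')\\&=(a_1\psi_1+a_2\psi_2)\dot\Theta+\sum_{1|2}a_K\,\iota_*(\dot\Theta'-\dot\Theta'').\end{aligned}$$
To check the second equality, note that $\dot\Theta'-\dot\Theta''$ equals $a_1\psi_1+a_2\psi_2+a_K(\psi'-\psi'')$ plus boundary terms. The boundary terms give chains with two nodes. Each chain occurs twice, with opposite signs.

Multiply by $\lambda_g\Theta^{g-1}/(g-1)!$ and use the two vanishing statements on each component. We obtain
$$2\lambda_g\,\mathsf X\Big(\frac{\Theta^g}{g!}\Big)=(a_1\psi_1+a_2\psi_2)\dot\Lambda+\sum_{1|2}a_K\,\iota_*\big(\dot\Lambda'\otimes\Lambda''-\Lambda'\otimes\dot\Lambda''\big).\tag{17}$$
For $g=0$ both sides vanish.

### 5.2. The recursion

Write $u=\sum_a\hat u_ae^{iax}$. Define differential operators $\mathsf K_{p,q}$ by
$$\eta\big(\mathsf K_{p,q}(v_1e^{ia_1x}),v_2\big)=\sum_{\substack{g\ge0,\ n\ge2\\2g-2+n>0}}\frac{(-\epsilon^2)^g}{(n-2)!}\sum_{a_3,\dots,a_n}e^{-ia_2x}\int\Lambda\,\psi_1^p\psi_2^q\,c_{g,n}(v_1,v_2,\hat u_{a_3},\dots,\hat u_{a_n}),$$
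where $a_2$ is determined by $\sum a_i=0$. Put $\mathsf K_p=\mathsf K_{p,0}$ and $\mathsf M_p=\mathsf K_{p,1}$. By the definition of the DR hierarchy [Bu, BRS],
$$\mathsf H=\mathsf K_0,\qquad\nabla\bar g_{\alpha,p}=\mathsf K_pe_\alpha .$$

Classes translate into operators as follows.

- The factors $ia_1$ and $-ia_2$ give composition with $\partial$ on the right and on the left, respectively.
- A sum $\sum_{1|2}$ gives a composition, with the first component acting first. The factor $ia_K$ inserts $\partial$ between the two operators.
- Replacing $\Lambda$ by $\dot\Lambda$ replaces $\mathsf K$ by $i\dot{\mathsf K}$.
- The factor $\nu_1$ gives $\mu$ on the right. Since $\mu$ is skew, $\nu_2$ gives $-\mu$ on the left, and $\mathsf m$ inserts $-\mu$ between the two operators.

Multiplied by $\psi_1^p$, equation (16) becomes, as in [Bu, BR1],
$$\mathsf K_{p+1}\partial+\partial\mathsf M_p-\mathsf H\partial\mathsf K_p=0.\tag{18}$$
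Apply Proposition 5 with $T=\psi_1^p\Theta^g/g!$ and use (17). This gives
$$\begin{aligned}&\mathsf K_{p+1}(p+1+\mu)-(1-\mu)\mathsf M_p+\mathsf K_p\mathcal U-\mathcal U\mathsf K_p-\mathsf H\mu\mathsf K_p\\&\qquad+\tfrac12\big(\dot{\mathsf K}_{p+1}\partial-\partial\dot{\mathsf M}_p+\mathsf H\partial\dot{\mathsf K}_p-\dot{\mathsf H}\partial\mathsf K_p\big)=0 .\end{aligned}$$
Add half the commutator of (18) with $x$:
$$\mathsf K_{p+1}(p+\tfrac32+\mu)+\mathsf K_p\mathcal U+\dot{\mathsf K}_{p+1}\partial=(\tfrac12-\mu)\mathsf M_p+\big(\mathcal U+\mathsf H(\tfrac12+\mu)+\dot{\mathsf H}\partial\big)\mathsf K_p .$$

Apply this to the constant vector $e_\alpha$, and then apply $\partial$. By (18), $\partial\mathsf M_pe_\alpha=\mathsf H\partial\mathsf K_pe_\alpha$. The result is exactly (4) for $p\ge0$. For $p=-1$, (4) reads $Pe_\alpha=(\frac12+\mu_\alpha)\partial\mathsf He_\alpha$, which is immediate from (3).

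### 5.3. The Poisson property

The operator (3) is skew-adjoint of degree 1. It equals $P^0$ modulo $\epsilon^2$, because $\mathsf H\equiv S_1$ and $\mathsf E=S_1+[S_1,\mu]+\mathcal U$.

Its Schouten bracket with $\partial$ vanishes [BRS]. We recall why. Let $h$ be a density of $\bar g$, and put $\zeta=\nabla\int xh-x\nabla\int h$, which does not depend explicitly on $x$. Write Lin for linearization in $u$. The Hessian of $\int xh$ is self-adjoint, so $\operatorname{Lin}\zeta-(\operatorname{Lin}\zeta)^\dagger=\dot{\mathsf H}$. Hence
$$P=(\operatorname{Lin}y)\,\partial+\partial\,(\operatorname{Lin}y)^\dagger,\qquad y=(\tfrac12-\mu)\nabla\bar g+\tfrac12\mathcal Uu+\partial\zeta .$$
So $-P$ is the Lie derivative of the Poisson operator $\partial$ along $y$, and $[P,\partial]=0$.

The Jacobi identity for the Schouten bracket now gives $[P,X_I]=\pm[\partial,[P,\bar g_I]]$. By (4), the field $[P,\bar g_I]$ is Hamiltonian for $\partial$, so this bracket vanishes. Thus the flows preserve $P$. By Corollary 2(3), $P$ is Poisson. ∎

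## 6. Proof of Theorem C

By Theorems A and B, the DR tau-cover has generators $G_m$ satisfying the Virasoro relations. They are even in $\epsilon$, by uniqueness.

Let $\tilde t$ denote the times with $t^{1,1}$ replaced by $t^{1,1}-1$, and put $\mathcal E=\sum\tilde t^I\partial/\partial t^I+\epsilon\,\partial/\partial\epsilon$. We use two known results.

1. The DR hierarchy has a string solution $u^{\rm str}$, vanishing at $t=0$, and a potential $F^{\rm DR}$. Both are power series in $t,\epsilon^2$, and $\partial_I\partial_JF^{\rm DR}=\Omega_{IJ}(u^{\rm str})$. The string and dilaton equations hold: $Q_{-1}(\tilde t,\partial_IF^{\rm DR})$ and $(\mathcal E-2)F^{\rm DR}$ are independent of $t$ [BDGR].
2. The strong DR/DZ equivalence holds for every CohFT: $F=F^{\rm DR}+\epsilon^2\Pi(u^{\rm str})$ for some $\Pi\in\mathcal A_0$ [BGR, BLS, BSS]. Here we have expressed the generator of the normal Miura transformation in the DR coordinates. The DZ two-point functions are $\Omega_{IJ}+\epsilon^2\partial_I\partial_J\Pi$.

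Let $\mathrm{ev}:\mathcal B\to\mathbb C[[t,\epsilon]]$ substitute $\tilde t$, $u^{\rm str}$ and $\partial_IF^{\rm DR}$ for $t$, $u$ and $f_I$. It commutes with the $\partial_I$. For homogeneous $b\in\mathcal B$ we have
$$\mathcal E\,\mathrm{ev}(b)=-(\deg b)\,\mathrm{ev}(b).\tag{19}$$
Indeed, the dilaton equation gives this for $f_I$ and the jets of $w$, and $u$ is a differential polynomial of degree zero in $w$.

We show by induction that $\mathrm{ev}(G_m)$ is independent of $t$. For the DR tau-structure, $w_1=\eta(e,u)$ [BDGR], so $\gamma_1=0$. Then $\mathcal D_{-1}w_1=\partial^2Q_{-1}$ by §3.3, so $N_{-1}$ is constant. The case $m=-1$ is therefore the string equation.

Suppose the claim holds for $m$. Then $\mathrm{ev}\circ\mathcal D_m$ kills all $f_I$ and all jets of $w$, so it vanishes. By (10), $\mathrm{ev}(Y_{m+1})=0$. Consequently
$$\partial_K\partial_L\,\mathrm{ev}(G_{m+1})=\mathrm{ev}(\mathcal D_{m+1}\Omega_{KL})=0 .$$
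Since $\deg G_{m+1}=-2$, (19) shows that the affine function $\mathrm{ev}(G_{m+1})$ is a combination of $\epsilon\tilde t^I$ and $\epsilon^2$. It is even in $\epsilon$, so it is a multiple of $\epsilon^2$. This completes the induction.

Thus $\mathrm{ev}\circ\mathcal D_m=0$ for all $m$. The relation $(m+2)G_m=\mathcal D_{-1}G_{m+1}-\mathcal D_{m+1}G_{-1}$ now gives $\mathrm{ev}(G_m)=0$.

The DZ tau-cover is obtained by replacing $\mathcal F$ with $\mathcal F+\epsilon^2\Pi$. By (9),
$$\mathcal D_m(\mathcal F+\epsilon^2\Pi)=G_m+\epsilon^2\mathcal D_m\Pi\equiv Q_m(t,f_I+\epsilon^2\partial_I\Pi)\pmod{\epsilon^2\mathcal A_0}.$$
So the $\mathcal D_m$ act on the DZ tau-function in the form (1). The left side is killed by ev, which says that $(\tilde L_m+O_m)Z=0$. A Miura transformation expresses $O_m$ in the DZ normal coordinates. ∎

## 7. Proof of Proposition D

A partial CohFT need not satisfy the gluing axiom for nonseparating nodes. Take $V=\mathbb C[y_1,y_2]/(y_1^2,y_2^2)$, and let $\eta(v,v')$ be the coefficient of $y_1y_2$ in $vv'$. The classes
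$$c_{g,n}(v_1,\dots,v_n)=\eta(v_1\cdots v_n,e)\in H^0(\overline{\mathcal M}_{g,n})$$
form a partial CohFT, the lift of the trivial CohFT in the sense of [CMS]. We give it a different grading from theirs: it satisfies (2) with $\delta=0$, $r=0$ and $\mu=y_1\partial_{y_1}-y_2\partial_{y_2}$.

Its flow $\partial_{1,1}$ is the $V$-valued KdV equation $u_t=uu_x+\frac{\epsilon^2}{12}u_{xxx}$. Suppose this flow preserves an operator $P=P^0+O(\epsilon)$ of degree 1. At $u=u_x=\dots=0$, the $\epsilon^2$ coefficient of $P$ is $b\,\partial^3$ for some $b\in\mathrm{End}(V)$.

Take the part of (5) that has order $\epsilon^2$ and is linear in the jets of $u$. Substitute $u=ve^{kx}$, apply the result to $v'e^{lx}$, and divide by $l(k+l)$:
$$(k+l)^2\,b(vv')-l^2\,v\,b(v')=\tfrac k4\Big(l\,(v-\mu v)v'+k\,v(\tfrac12+\mu)v'\Big).$$
The coefficient of $k^2$ gives $4b(vv')=v(\frac12+\mu)v'$. The choices $(v,v')=(y_1,e)$ and $(e,y_1)$ give $\frac12y_1=\frac32y_1$, a contradiction.

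So no such $P$ exists. The argument of §5.3 shows that (4) would imply invariance of (3), so (4) fails. Theorem A excludes a symmetry (1) with $m=1$. ∎

## References

- [BB] O. Brauer, A. Buryak, *The bihamiltonian structures of the DR/DZ hierarchies at the approximation up to genus one*, Funct. Anal. Appl. 55 (2021).
- [BDGR] A. Buryak, B. Dubrovin, J. Guéré, P. Rossi, *Tau-structure for the double ramification hierarchies*, Comm. Math. Phys. 363 (2018).
- [BGR] A. Buryak, J. Guéré, P. Rossi, *DR/DZ equivalence conjecture and tautological relations*, arXiv:1705.03287.
- [BLS] X. Blot, D. Lewański, S. Shadrin, *On the strong DR/DZ equivalence conjecture*, arXiv:2405.12334.
- [BR1] A. Buryak, P. Rossi, *Recursion relations for double ramification hierarchies*, arXiv:1411.6797.
- [BR2] A. Buryak, P. Rossi, *Bihamiltonian structure of the DR hierarchy in the semisimple case*.
- [BRS] A. Buryak, P. Rossi, S. Shadrin, *Towards a bihamiltonian structure for the double ramification hierarchy*, arXiv:2007.00846.
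- [BSS] X. Blot, A. Sauvaget, S. Shadrin, *The master relation for polynomiality and equivalences of integrable systems*, arXiv:2406.16632.
- [BSSZ] A. Buryak, S. Shadrin, L. Spitz, D. Zvonkine, *Integrals of ψ-classes over double ramification cycles*, Amer. J. Math. 137 (2015).
- [Bu] A. Buryak, *Double ramification cycles and integrable hierarchies*, Comm. Math. Phys. 336 (2015).
- [CJ] E. Clader, F. Janda, *Pixton's double ramification cycle relations*, Geom. Topol. 22 (2018).
- [CMS] G. Carlet, D. Makris, S. Shadrin, *Lifts of partial cohomological field theories and examples of bi-Hamiltonian structures in the non-semisimple case*, arXiv:2607.22084.
- [DZ1] B. Dubrovin, Y. Zhang, *Frobenius manifolds and Virasoro constraints*, Selecta Math. 5 (1999).
- [DZ2] B. Dubrovin, Y. Zhang, *Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov–Witten invariants*, arXiv:math/0108160.
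- [FP] C. Faber, R. Pandharipande, *Hodge integrals, partition matrices, and the $\lambda_g$ conjecture*, Ann. of Math. 157 (2003).
- [Gi] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).
- [Ha] R. Hain, *Normal functions and the geometry of moduli spaces of curves*, Handbook of Moduli I (2013).
- [JPPZ] F. Janda, R. Pandharipande, A. Pixton, D. Zvonkine, *Double ramification cycles on the moduli spaces of curves*, Publ. Math. IHÉS 125 (2017).
- [LWZ1] S.-Q. Liu, Z. Wang, Y. Zhang, *Variational bihamiltonian cohomologies and integrable hierarchies II: Virasoro symmetries*, arXiv:2109.01845.
- [LWZ2] S.-Q. Liu, Z. Wang, Y. Zhang, *Linearization of Virasoro symmetries associated with semisimple Frobenius manifolds*, arXiv:2109.01846.
- [MW] S. Marcus, J. Wise, *Stable maps to rational curves and the relative Jacobian*, preprint (2013).
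- [OA] OpenAI, *Virasoro constraints for projective complete intersections*, preprint (2026).
- [OP] A. Okounkov, R. Pandharipande, *Virasoro constraints for target curves*, Invent. Math. 163 (2006).
- [Sp] P. Spelier, *Polynomiality of the double ramification cycle*, preprint (2024).
- [Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
- [ZM] J. Zubelli, F. Magri, *Differential equations in the spectral parameter, Darboux transformations and a hierarchy of master symmetries for KdV*, Comm. Math. Phys. 141 (1991).
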